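# Rigid multiples of fixed Lagrangians in hyperkähler varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a hyperkähler variety of $K3^{[m]}$-type with a polarization of square two, and let $\Omega$ be the positive component of the fixed locus of its antisymplectic involution. O'Grady conjectured that a multiple of $\Omega$ moves in a family of Lagrangian cycles covering $X$, as happens for $m\le 2$. We disprove this for every $m\ge 3$ and in both divisibilities: if $X$ is very general, no multiple of $\Omega$ moves at all. The proof shows by degeneration that $\Omega$ has no nonzero multivalued holomorphic one-form.

## 1. Introduction

Fixed loci of involutions are one of the few sources of Lagrangian subvarieties in general polarized hyperkähler varieties. Let $(X,\lambda)$ be a complex polarized hyperkähler variety of $K3^{[m]}$-type with $\lambda^2=2$. The divisibility of $\lambda$ is $1$ or $2$, and the second case requires $4\mid m$. Each case forms a single deformation family. There is a unique involution $\tau$ of $X$ with invariant lattice $\mathbb Z\lambda$.

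Flapan, Macrì, O'Grady and Saccà [FMOS1, FMOS2] determined the components of its fixed locus. In divisibility one it is connected, and we call it $\Omega$. In divisibility two it is $F\sqcup\Omega$, with $F$ Fano of index three. In both cases $\Omega$ is the *positive* component: the lift of $\tau$ to the polarization that is trivial on global sections is trivial on the fibres over $\Omega$. For $m=4n$ and divisibility two, these are the varieties $F_n$ and $\Omega_n$ of Zuliani [Z], who computed the Hodge numbers of $F_2$ by degeneration. Here we use degenerations to study $\Omega$ in all dimensions.

### 1.1. Motivations

Covering families of Lagrangian subvarieties are expected to produce symplectic moduli spaces of sheaves on $X$, as linear systems of curves do on a K3 surface. The following conjecture proposes where to find one.

**Conjecture 1.1** (O'Grady). *For some $a\ge1$, the cycle $a\Omega$ belongs to a connected family of effective Lagrangian cycles covering $X$.*

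In divisibility two this is [Z, Conjecture 1.2]. The expectation is also stated in [FMOS1, §1.1], and the question is posed for both divisibilities in [FMOS2, §1].

For $m=1$, the curve $\Omega$ is the ramification curve of a double plane, and it moves. For $m=2$, the variety $X$ is a double EPW sextic. There $\Omega$ does not move, but $2\Omega$ lies in a covering family by work of Ferretti and O'Grady; see [FMOS2, §1]. The same source records the question as open already for the Lehn–Lehn–Sorger–van Straten eightfold.

### 1.2. Results

We prove that the known cases are the only ones.

**Theorem 1.2.** *Let $m\ge3$ and fix the divisibility. For every $a\ge1$ there is a dense Zariski open set of pairs $(X,\lambda)$ for which $a\Omega$ is an isolated point of the Chow variety of $X$. In particular, for very general $(X,\lambda)$ no positive multiple of $\Omega$ moves, and Conjecture 1.1 is false.*

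A deformation of a smooth Lagrangian gives a holomorphic one-form on it. A deformation of its $a$-th multiple gives an $a$-valued one, possibly branched (Lemma 2.1). Theorem 1.2 therefore follows from a vanishing theorem.

**Theorem 1.3.** *Let $m\ge3$ and fix the divisibility. For every $a\ge1$ there is a dense Zariski open set of pairs $(X,\lambda)$ for which $\Omega$ has no nonzero $a$-valued holomorphic one-form.*

**Corollary 1.4.** *For every $(X,\lambda)$ with $m\ge3$, the group $\pi_1(\Omega)$ has only finitely many semisimple complex representations of each rank, up to isomorphism. Every finite étale cover of $\Omega$ has $b_1=0$.*

Lemma 2.1 also shows that the multiples of $F$ never move, as expected in [Z], because a Fano manifold has no symmetric differentials.

*Sketch of the proof of Theorem 1.3.* We use two degenerations constructed in [FMOS1]. In each, the limit of $\Omega$ has double normal crossings in codimension one. A multivalued form acquires poles along the double locus, of logarithmic or fractional order, and the main task is to control them.

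In divisibility two, the limit of $\Omega$ is birational to the space of points of order two on the Jacobians of the curves in a linear system on a K3 surface. In Section 3 we show that this space has no multivalued forms, by making the surface hyperelliptic. In Section 4 we exclude the poles. The reason is that the normal bundle of the double locus has degree zero but is not numerically trivial.

In divisibility one, treated in Section 5, we degenerate $X$ to the symmetric power of a double plane branched along a sextic $C$. The limit form defines a positive current on $C^m$ that has degree zero on the curves along which two points move together. The modified diagonal of $C^3$ then forces the current to vanish. ∎

The link between branched deformations and multivalued forms appears, for special Lagrangians, in work of Donaldson [Do] and He [He]. Multivalued holomorphic forms are the points of the spectral base of Higgs bundle theory; see [DW, HLM]. The geometry in Lemmas 4.2 and 4.3 is closely related to that of Aravena [Ar].

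### 1.3. Open questions

Our theorems leave the following undecided.

- Can a multiple of $\Omega$ move on a special $X$ with $m\ge3$?
- Is $\pi_1(\Omega)$ finite for $m\ge3$?

They also place no restriction on covering families that contain no multiple of $\Omega$.

## 2. Multivalued one-forms

In this section we relate moving cycles to multivalued forms and describe the limits of such forms. We write $T^*_Y$ for the cotangent bundle and $\mathbb D$ for a small disc.

### 2.1. Definitions

Let $\mathcal E$ be a vector bundle on a reduced complex space $Y$. An *$a$-valued section* $s$ assigns to each point an unordered $a$-tuple $s_1,\dots,s_a$ of vectors in the fibre, in such a way that the power sums $P_j(s)=\sum_i s_i^j$ are holomorphic sections of $\operatorname{Sym}^j\mathcal E$. The sums $P_1,\dots,P_a$ determine $s$, and the tuples $(P_1,\dots,P_a)$ that occur are characterized by polynomial identities.

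Multivalued sections can be pulled back and pushed through maps of bundles. On a normal space they extend across subsets of codimension two. An algebraic multivalued section splits into single-valued *branches* on a finite normal cover. A *multivalued form* is a multivalued section of $T^*_Y$.

Let $D=\{z=0\}$ be a smooth prime divisor with normal bundle $N$, and let $s$ be meromorphic along $D$. Put
$$\operatorname{ord}_D s=\min_j\tfrac1j\operatorname{ord}_DP_j(s).$$
For rational $c\le\operatorname{ord}_Ds$, the section $z^{-c}s$, taken with all its determinations, is regular. Its restriction to $D$ is a multivalued section of $\mathcal E\otimes N^{-c}$. This means that its $j$-th power sum is a section of $\operatorname{Sym}^j\mathcal E\otimes N^{-jc}$, and is zero unless $jc\in\mathbb Z$. The restriction is nonzero exactly when $c=\operatorname{ord}_Ds$.

Taking a nonzero power sum shows that, on a complete curve, a nonzero multivalued section of a $\mathbb Q$-line bundle has total vanishing order at most the degree.

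**Lemma 2.1.** *Let $Z$ be a smooth connected Lagrangian subvariety of a projective hyperkähler variety $X$. If $aZ$ is not isolated in the Chow variety, then $Z$ has a nonzero $a$-valued form.*

*Proof.* Choose a nonconstant holomorphic arc of cycles $Z_t$ with $Z_0=aZ$. Cover $Z$ by charts with coordinates $(x,y)$ in which $Z=\{y=0\}$. For small $t$, the cycle $Z_t$ is locally the graph of an $a$-valued holomorphic function $y(x,t)$ [Ba].

Transitions between charts have the form $x'=\varphi(x)+O(|y|)$ and $y'=G(x)y+O(|y|^2)$. So the order $c>0$ of $y$ along $t=0$ is the same in all charts. It is finite because the arc is nonconstant, and after a base change it is an integer.

In the rescaled coordinates $(x,t^{-c}y)$, the transitions converge to those of $N_{Z/X}$. Hence the limits of $t^{-c}y$ glue to a nonzero $a$-valued section of $N_{Z/X}\simeq T^*_Z$. ∎

### 2.2. Limits and poles

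We call a scheme *nodal* if its only singularities are double normal crossings.

**Lemma 2.2.** *Let $\mathcal Y\to\mathbb D$ be flat and projective, with $\mathcal Y$ reduced and $\mathcal Y_t$ normal for $t\ne0$. Let $Y$ be a nodal Zariski open subscheme of $\mathcal Y_0$ meeting every component of $\mathcal Y$. Let $\widetilde Y$ be its normalization, and let $D\subset\widetilde Y$ be the divisor over its singular locus.*

*Suppose that the smooth locus of $\mathcal Y_t$ has a nonzero $a$-valued form for uncountably many $t$. Then there is a nonzero algebraic $a$-valued section $\eta$ of $T^*_{\widetilde Y}(\log D)$. If its residues vanish, the form $\eta|_D$ is invariant under the gluing involution of $D$.*

*Proof.* We may normalize $\mathcal Y$, since this changes nothing along $Y$ or over $t\neq0$.

For $j\le a$, the reflexive $j$-th symmetric power of the relative cotangent sheaf has locally free direct image on $\mathbb D$. For all but countably many $t$, its fibre is the space of symmetric differentials on the smooth locus of $\mathcal Y_t$. Tuples of power sums form a closed analytic cone in the sum of these bundles. Its weighted projectivization is proper over $\mathbb D$, and by assumption it dominates $\mathbb D$. So after a base change $t=s^N$ there is a nonzero holomorphic family $\eta_s$ of $a$-valued forms.

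Near a double point of $Y$ the family is $xy=\varphi(w,t)$, with $\varphi(w,0)=0$ and $\varphi\not\equiv0$. Away from a subset of codimension two in $Y$, we can take $\varphi=t^e$. There the reflexive relative cotangent sheaf $\mathcal E$ is free, with basis $dx/x=-dy/y$ and the $dw_i$. It is compatible with base change and pulls back to $T^*_{\widetilde Y}(\log D)$.

After a further base change, multiply $\eta_s$ by a power of $s$ so that the minimum of its orders along the components of $Y$ is zero. By normality it is then a regular multivalued section of $\mathcal E$. Restrict it to $s=0$, pull it back to $\widetilde Y$, and extend it in codimension two. The last assertion holds because the section comes from $Y$. ∎

Taking all conjugates of $\eta_s$ gives a multivalued section $\widetilde\eta$ of $\mathcal E$ on the original family. Its restriction to $t=0$ consists of copies of $\eta$. We will use it in Section 5.

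A multivalued logarithmic form with zero residue need not be regular, as $\pm z^{-1/2}dz$ shows. The next lemma covers both kinds of poles.

**Lemma 2.3.** *Let $D$ be a smooth connected divisor in a manifold $Y$, with normal bundle $N$. Let $\eta$ be a multivalued section of $T^*_Y(\log D)$.*

1. *If the residue of $\eta$ is nonzero, there is a nonzero holomorphic function $\rho$ on $D$ such that $N$ has a holomorphic connection on $\{\rho\ne0\}$.*
2. *If the residue is zero but $\eta$ is not a section of $T^*_Y$, then $N^{-j}$ has a nonzero section for some $j>0$.*

*Proof.* Put $r=\langle\eta,z\partial_z\rangle$, where $D=\{z=0\}$.

In case (1), choose $j$ with $\rho=\sum_ir_i^j|_D\ne0$. Then $\sum_i r_i^{j-1}\eta_i|_D$ is single-valued and has residue $\rho$. Over $\{\rho\neq0\}$ it splits
$$0\to T^*_D\to T^*_Y(\log D)|_D\to\mathcal O_D\to0,$$
whose extension class is, up to sign, the Atiyah class of $N$.

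In case (2), $c=\operatorname{ord}_Dr$ lies strictly between $0$ and $1$. The field $z\partial_z$ is independent of the coordinates modulo $z\,T_Y(-\log D)$. So $z^{-c}r|_D$ is a global nonzero multivalued section of $N^{-c}$. ∎

**Lemma 2.4.** *Let $\mathcal X\to\mathbb D$ be flat, with a fibrewise involution. Let $o\in\mathcal X_0$ be a fixed point at which $\mathcal X_0$ is the product of an $A_1$ surface singularity and a smooth germ. Suppose that the fixed set in $\mathcal X_0$ has two branches at $o$. Then near $o$*
$$\mathcal X=\{xy-z^2=\varphi(w,t)\},\qquad \varphi(w,0)=0,$$
*where the involution fixes $x$ and $y$, negates $z$, and is linear in $w$. In particular the fixed scheme is flat over $\mathbb D$ with nodal central fibre.*

*Proof.* Embed $\mathcal X$ equivariantly as a hypersurface in $T_o\mathcal X_0\times\mathbb D$, with a semi-invariant equation. On $t=0$ the quadratic part has rank three. An anti-invariant quadratic form has even rank, so the equation is invariant.

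The equivariant Morse lemma with parameters puts the equation in the form $Q(x,y,z)=\varphi(w,t)$, and the type of the singularity gives $\varphi(w,0)=0$. The fixed set has two branches only if the involution fixes exactly a plane in the $(x,y,z)$-space. The form $Q$ is nondegenerate on this plane. ∎

## 3. Points of order two on curves in a K3 surface

In this section $g\ge4$ is even. For a polarized K3 surface $(S,H)$ of genus $g$, let $R(S)$ be the space of pairs $(C,\xi)$, where $C\in|H|$ is smooth and $\xi\in\operatorname{Pic}^0(C)$ has order two. Our goal is the following.

**Theorem 3.1.** *There is a K3 surface $S$ of genus $g$ with $\operatorname{Pic}(S)=\mathbb ZH$ such that the smooth projective models of $R(S)$ have no nonzero multivalued form.*

### 3.1. The hyperelliptic degeneration

On the Hirzebruch surface $\mathbb F_1$, let $L$ be the fibre class and $E$ the negative section. Put $P=|E+\frac g2L|\simeq\mathbb P^g$. Choose a general curve $B\in|-2K_{\mathbb F_1}|$. It has genus $9$, and the ruling makes it a simply branched cover of $\mathbb P^1$ of degree four. For $\Gamma\in P$ we have $\Gamma\cdot B=2g+2$.

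The double cover $S_0\to\mathbb F_1$ branched along $B$ has a primitive polarization $H_0$ of genus $g$ with $|H_0|=P$. Deform $(S_0,H_0)$ over $\mathbb D$ so that the very general fibre has Picard rank one. Let $\mathcal Y$ be the normalization of $P\times\mathbb D$ in the cover defined by the points of order two.

Suppose that $\Gamma$ is smooth and transverse to $B$. The two-torsion points on the hyperelliptic curve over $\Gamma$ correspond to even subsets of $\Gamma\cap B$ modulo complement. The Weil pairing is the parity of the intersection. Each nonzero class has a unique representative of size $d\in\{2,4,\dots,g\}$. Set
$$Y_d=\{(\Gamma,Z)\in P\times B^{(d)}: Z\le\Gamma|_B\}.$$
This is finite and flat over $P$. It is irreducible by the uniform position theorem [ACGH, III.1].

There is an open set $P^\circ\subset P$, with complement of codimension two, whose members are of three kinds:

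- smooth and transverse to $B$;
- smooth with one simple tangency to $B$;
- of the form $\Gamma'+L_0$, with $\Gamma'$ irreducible and $L_0$ a fibre, and meeting $B$ in distinct points.

Over the last locus, let $D_d^+\subset Y_d$ be the divisor where $Z$ has exactly one point on $L_0$. Let $D_d^-$ be the divisor where it has exactly three.

**Lemma 3.2.** *Over $P^\circ$ the scheme $\mathcal Y_0$ is nodal. Its normalization is $\bigsqcup_d Y_d|_{P^\circ}$, and the divisor over its singular locus is the union of the $D_d^\pm$. For $d\le g-2$, the divisor $D_d^+$ is glued to $D_{d+2}^-$ by*
$$(\Gamma'+L_0,\ p+Z')\longmapsto(\Gamma'+L_0,\ L_0|_B-p+Z').\tag{3.1}$$

*Proof.* Each node of a curve in $|H_0|$ has a smoothing parameter $u$, a function on $P\times\mathbb D$ near that curve. Its restriction to $P$ has nonzero differential, because $|H_0|$ is base point free. The monodromy around $u=0$ is the transvection in the vanishing cycle.

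At a simple tangency there is one node. The cover consists of trivial sheets and sheets $w^2=u$, and $\mathcal Y_0$ is smooth.

Over $\Gamma'+L_0$ there are two nodes, with parameters $u_1,u_2$. Modulo two, both vanishing cycles are the class of the four points $L_0\cap B$. The cover therefore consists of trivial sheets and sheets $w^2=u_1u_2$. The latter join $Z$ to its symmetric difference with $L_0\cap B$, whenever $|Z\cap L_0|$ is odd.

The divisors $u_1=0$ and $u_2=0$ are distinct, since the very general $|H_t|$ has no reducible member. So these sheets are normal. On $t=0$ the two divisors coincide, and the central fibre is nodal. ∎

Suppose that Theorem 3.1 is false. A form on a smooth projective model of $R(S_t)$ gives one on the smooth locus of $\mathcal Y_t$, by extension in codimension two. Lemma 2.2 then gives multivalued logarithmic forms $\eta_d$ on the $Y_d|_{P^\circ}$, not all zero.

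### 3.2. The poles of the limit form

**Lemma 3.3.** *The form $\eta_d$ is regular along $D_d^+$.*

*Proof.* Let $Y'$ be the space of pairs $(\Gamma',Z')$, where $\Gamma'\in|\Gamma-L|$ is general and $Z'\le\Gamma'|_B$ has degree $d-1$. Here general means that $\Gamma'$ is irreducible and meets $B$ transversally, outside the fibres tangent to $B$.

The system $|\Gamma-L|$ maps $B$ birationally to a curve of degree $2g-2$ in $\mathbb P^{g-2}$. By uniform position, $Y'$ is irreducible. The map $Y'\to\operatorname{Pic}(B)$ given by $Z'$ is nonconstant, because exchanging one point of $Z'$ for another point of $\Gamma'\cap B$ changes its class.

Write $L_p$ for the fibre through $p$, and consider
$$j:B\times Y'\to Y_d,\qquad(p,\Gamma',Z')\mapsto(\Gamma'+L_p,\ p+Z').$$
The divisor $(\Gamma'+L_p)|_B$ is reduced except for at most one double point. So along the image of $j$, the map $Y_d\to P$ is locally étale or a double cover with smooth branch divisor. In particular $Y_d$ is smooth there.

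The curve $\Gamma'+L_p$ determines $\Gamma'$ and $L_p$, also to first order. Moreover $\Gamma'$ meets $L_p$ only once, and $Y'$ is étale over $|\Gamma-L|$. It follows that $j$ is an isomorphism onto a dense open subset of the closure of $D_d^+$. Its image misses the closure of $D^-_d$, since at most two points of $p+Z'$ lie on $L_p$. Thus, near this image, $\eta_d$ extends as a logarithmic form along the smooth divisor $B\times Y'$.

We compute the normal bundle $N$ of this divisor. The variety $Y_d$ is the zero scheme of a section of $\mathcal O_P(1)\boxtimes\mathcal O_B(\Gamma)^{[d]}$, where the second factor is the tautological bundle. For a line bundle $\Lambda$ on $B$, the determinant of $\Lambda^{[d]}$ restricts to $\Lambda(-Z')$ on the curve $p\mapsto p+Z'$. Also $T^*_{B^{(d)}}=K_B^{[d]}$. Adjunction gives, on $B\times\{(\Gamma',Z')\}$,
$$K_{Y_d}=K_B+\Gamma-2Z'+(d-g-1)L,\qquad N=2Z'-\Gamma+(g+1-d)L.$$
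So $N$ has degree $2g-2d\ge0$ on these curves, and it defines a nonconstant map $Y'\to\operatorname{Pic}(B)$.

In case (1) of Lemma 2.3, the function $\rho$ comes from $Y'$, and the connection makes this map constant. In case (2), $N^{-j}$ has a section on the general curve $B$ and has degree at most zero. It is then trivial there, and again the map is constant. Both cases are impossible. ∎

**Lemma 3.4.** *For $d\ge2$, each branch of a multivalued form on $B^{(d)}$ is $\sum_i\beta(p_i)$ for some $\beta\in H^0(B,K_B)$.*

*Proof.* Pull the form back to $B^d$. Its $i$-th component is a multivalued section of $\mathrm{pr}_i^*K_B$, so it is independent of the other variables. Choose a Galois cover $B'\to B$, with group $G$, that splits all these components. On $(B')^d$ each branch is then $\sum_i\beta_i(p_i)$, where the $\beta_i$ are sections of the pullback of $K_B$.

A covector pulled back from $B^{(d)}$ has equal $i$-th and $j$-th components where $p_i=p_j$ in $B$. Hence $\beta_i=\gamma^*\beta_j$ for all $i\ne j$ and all $\gamma\in G$. So the $\beta_i$ are equal and $G$-invariant. ∎

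*Proof of Theorem 3.1.* Let $U\subset B^{(d)}$ be the set of divisors imposing independent conditions on $P$. Its complement has codimension at least two. Indeed, a divisor in the complement would have a $g$-dimensional preimage in the irreducible $g$-fold $Y_d$.

Over $U$ the variety $Y_d$ is a $\mathbb P^{g-d}$-bundle. This bundle misses the closure of $D_d^-$, because three points on a fibre impose dependent conditions. By Lemma 3.3, $\eta_d$ is regular on it. Projective space has no symmetric differentials, so $\eta_d$ descends to $U$, and it extends to $B^{(d)}$. In particular all residues vanish.

Let $d\le g-2$. The gluing (3.1) matches the branches $\beta$ of $\eta_d$ bijectively with the branches $\beta'$ of $\eta_{d+2}$. The trace of $\beta'$ along $B\to\mathbb P^1$ is zero. Writing $Z'=\sum p_i$, we get
$$\beta(p)+\sum_i\beta(p_i)=-\beta'(p)+\sum_i\beta'(p_i)\qquad\text{on }B\times Y'.$$
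The map $Y'\to B^{(d-1)}$ is dominant. So $\beta=-\beta'$ and $\beta=\beta'$, and $\eta_d=\eta_{d+2}=0$. Since $g\ge4$, all the $\eta_d$ vanish, a contradiction. ∎

## 4. The divisorial contraction in divisibility two

In this section $m=g=4n$, and we prove the following.

**Theorem 4.1.** *For every $n\ge1$ there is a pair $(X,\lambda)$ of dimension $8n$ and divisibility two such that $\Omega$ has no nonzero multivalued form.*

Take $S$ as in Theorem 3.1 and put $h=c_1(H)$. Consider the Mukai vectors
$$v=(0,h,1-g),\quad\lambda=(2,-h,2n-1),\quad f=(0,0,-1),\quad\delta=\lambda-f.$$
We identify vectors in $v^\perp$ with divisor classes on moduli spaces. The vector $\delta$ is the class of the slope-stable Lazarsfeld–Mukai bundle $A$. Its dual is globally generated, with $2n+2$ sections and no higher cohomology [La].

For $\epsilon>0$, let $\sigma_\epsilon$ be the stability condition whose heart $\mathcal A$ is the tilt of $\operatorname{Coh}(S)$ at the slope of $A$, with central charge
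$$Z_\epsilon(x)=(\lambda+\epsilon f,x)+i\,(v,x).$$
The duality $\Psi=R\mathcal Hom(-,\mathcal O_S(-H))[1]$ sends stable objects of phase $\theta\in(0,1)$ to stable objects of phase $1-\theta$. Put $M=M_{\sigma_\epsilon}(v)$ for small $\epsilon$. This is the space $M_{\rm last}$ of [FMOS1, Z].

We use the following results of [FMOS1, §§2–5], in particular its Lemmas 3.22–3.24 and Proposition 5.11.

**(a)** The functor $\Psi$ induces an antisymplectic involution $\tau$ of $M$, with two fixed components $\Sigma$ and $\Omega'$. The map $(C,\xi)\mapsto i_*\xi$ is birational from $R(S)$ to $\Omega'$.

**(b)** The class $\lambda$ defines an equivariant contraction $M\to\overline M$ of a divisor $\Delta=\bigsqcup_{k\ge1}\Delta(k)$ of class $\delta$. The stratum $\Delta(k)$ is a $\operatorname{Gr}(k,2k)$-bundle over a smooth moduli space $M_k\subset\overline M$ of dimension $2g-2k^2$. Its points are extensions $A^{\oplus k}\to E\to G$. Here $A$ and $G\in M_k$ are nonisomorphic objects, stable of the same phase for a stability condition on the wall.

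**(c)** The fixed locus in $\overline M$ is the disjoint union of the images $\overline\Sigma$ and $\overline\Omega$. A lift of the involution to $\lambda$ has opposite signs on them.

**(d)** There is a projective smoothing of $\overline M$ with a fibrewise involution. Its other fibres are pairs $(X_t,\lambda_t)$ of square two and divisibility two, with their involutions.

Since $\lambda=f+\delta$ has a section that does not vanish on $\Omega'$, the positive components $\Omega_t$ specialize to $\overline\Omega$.

### 4.1. The double locus

The dimensions in the next lemma agree with Aravena's description of the fibres of $\Omega'\to\overline\Omega$ as orthogonal Grassmannians [Ar]. We give a direct proof.

**Lemma 4.2.** *If nonempty, $\Omega'\cap\Delta(k)$ has codimension $k(k+1)/2$ in $\Omega'$. The intersection with $\Delta(1)$ is transverse.*

*Proof.* A fixed object $E$ has a perfect pairing $\varphi:E\otimes^LE\to\mathcal O_S(-H)[1]$, unique up to a scalar. It is symmetric or skew, and its type is locally constant on the fixed locus. For $E=i_*\xi$ it factors through $i_*(\xi^{2})=\mathcal O_C$, so it is symmetric. Hence it is symmetric on all of $\Omega'$.

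Tensoring with the skew pairing $A^\vee\otimes A^\vee\to\mathcal O_S(H)$ gives a skew pairing $\psi$ on $A^\vee\otimes E$ with values in $\mathcal O_S[1]$. By Serre duality, $\psi$ identifies $\operatorname{Ext}^1(A,E)$ with the dual of $W=\operatorname{Hom}(A,E)$. For $e\in\operatorname{Ext}^1(E,E)$ define a bilinear form on $W$ by
$$\beta_e(s,s')=\psi(es\otimes s').$$
The differential of $\tau$ is characterized by $\varphi\circ(\tau e\otimes1+1\otimes e)=0$. Therefore $\beta_{\tau e}$ is the transpose of $\beta_e$.

Let $E\in\Delta(k)$, so that $\dim W=k$. The dual of $\beta$ is the map $\operatorname{Ext}^1(E,A\otimes W)\to\operatorname{Ext}^1(E,E)$. Its kernel is the cokernel of $\operatorname{Hom}(E,E)\to\operatorname{Hom}(E,G)=\mathbb C$, which is zero. So $\beta$ is surjective.

The kernel of $\beta$ contains $T_E\Delta(k)$, and the two are equal because both have codimension $k^2$. By equivariance, $\beta$ maps $T_E\Omega'$ onto the symmetric forms. The fixed locus in $\Delta(k)$ is smooth, so both claims follow. ∎

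Put $D=\Omega'\cap\Delta$ and $D^\circ=\Omega'\cap\Delta(1)$. The divisor $D$ is smooth outside a subset of codimension three in $\Omega'$. Hence its irreducible components $D_i$ are disjoint. Write $D_i^\circ=D_i\cap D^\circ$. The normal bundle $N$ of $D^\circ$ has class $\delta$.

The symplectic form pairs the normal direction of $\Delta(1)$ with the direction of its $\mathbb P^1$-fibres. By transversality, $\tau$ acts nontrivially on each fibre that meets $\Omega'$. By (c), both fixed points of that fibre lie in $\Omega'$. Exchanging them defines a free involution $\kappa$ of $D^\circ$.

Along $M_1$ the variety $\overline M$ has transverse $A_1$ singularities. By Lemma 2.4, the limit of the $\Omega_t$ is nodal along
$$Y=\overline\Omega\setminus\bigcup_{k\ge2}M_k.$$
The normalization of $Y$ is $\widetilde Y=\Omega'\setminus\bigcup_{k\ge2}\Delta(k)$, and $D^\circ$ is glued to itself by $\kappa$.

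By adjunction, $\mathcal O(\Delta)$ restricts to the relative canonical bundle of $\Delta(1)\to M_1$. Two disjoint sections of a $\mathbb P^1$-bundle have dual normal bundles, so $N\otimes\kappa^*N$ is trivial. A general curve cut on $D$ by $g-2$ divisors in a large multiple of $\lambda$ lies in $D^\circ$ and is $\kappa$-invariant. Consequently
$$\delta\cdot\lambda^{g-2}\cdot D'=0\quad\text{for every }\kappa\text{-invariant union }D'\text{ of components of }D.\tag{4.1}$$

### 4.2. The normal bundle

**Lemma 4.3.** *The class $\delta^2$ is not numerically trivial on $\Omega'$.*

*Proof.* We construct a complete surface mapping to $\Omega'$ on which $\delta^2\neq0$.

*Choice of points.* A subspace of $H^0(A^\vee)$ of dimension at least three generates $A^\vee$ outside a finite set. Indeed, by stability a rank one subsheaf has at most one section. A globally generated rank two subsheaf has determinant $H$, or else it has trivial determinant and at most two sections.

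For $n\ge2$ we can therefore choose successively $n-1$ distinct points, forming a set $Z_0$, and then a smooth complete curve $T\subset S\setminus Z_0$, such that
$$H^1(A^\vee\otimes I_Z)=0\quad\text{for all }Z=Z_0\cup\{q\},\ q\in T.\tag{4.2}$$
For $n=1$ the same holds with $Z_0=\emptyset$ and $T=S$.

*Stability.* We claim that every nonsplit extension
$$\Psi I_Z\to E\to I_Z\tag{4.3}$$
defines a point of $M$. The values of $\operatorname{Im}Z_\epsilon$ lie in $(g-1)\mathbb Z$, and $Z_\epsilon(I_Z)=-1+\epsilon+i(g-1)$.

The simple objects of $\mathcal A$ of phase one are the skyscraper sheaves and the shifts $V[1]$ of slope-stable bundles with the slope of $A$ [Hu]. None maps nontrivially to $I_Z$. Thus $I_Z$, and hence $\Psi I_Z$, is stable for every $\epsilon>0$.

Write $v(V)=(2r,-rh,s)$. The inequality $v(V)^2\ge-2$ gives $(\lambda,v(V))=rg-2s\ge r-1/r$. This number is even. So every simple object of phase one other than $A[1]$ has $\operatorname{Re}Z_\epsilon\le-2$.

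Let $\epsilon<1$. A destabilizing subobject $E'\subset E$ would have imaginary part $g-1$ and real part at most zero. It cannot lie in $\Psi I_Z$, whose phase is less than $1/2$. So it injects into $I_Z$, with a cokernel $Q$ of phase one, and $Q\ne0$ because the extension is nonsplit.

By (4.2) and Serre duality, $\operatorname{Hom}(I_Z,A[1])=0$. Hence $Q$ has a simple quotient other than $A[1]$, and $\operatorname{Re}Z_\epsilon(E')\ge1+\epsilon$. This contradiction proves the claim.

*Fixed extensions.* At $\epsilon=1$ the objects $I_Z$ and $\Psi I_Z$ are stable of the same phase and are not isomorphic. By Riemann–Roch, the spaces
$$\operatorname{Ext}^1(I_Z,\Psi I_Z)=H^0(I_Z\otimes I_Z\otimes\mathcal O_S(H))^\vee$$
form a bundle $\mathcal V$ of rank $2n+1$ on $T$. Exchanging the two factors $I_Z$ splits it as $\mathcal V^+\oplus\mathcal V^-$.

The fibres of $\mathcal V^+$ are $H^0(I_Z^2(H))^\vee$. Since $\wedge^2I_Z=K_S|_Z$, we have $\mathcal V^-\simeq\mathcal O_T^{n-1}\oplus\mathcal O_T(-H)$. So $\mathcal V^+$ has rank $n+1$.

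The morphism $\mathbb P(\mathcal V)\to M$ intertwines this exchange with $\tau$. The class $\lambda$ has degree $|(\lambda,v(I_Z))|=1$ on lines in the fibres. Its linearization therefore has opposite signs on $\mathbb P(\mathcal V^+)$ and $\mathbb P(\mathcal V^-)$. By (c), one of the two maps to $\Omega'$. Call it $\mathbb P(\mathcal V')$; we do not need to know which it is.

*The class $\delta$.* The spaces $\operatorname{Hom}(A,I_Z)$ form a rank two bundle $\mathcal U$ on $T$ with $c_1(\mathcal U)=-H$. By relative duality, the complexes $R\operatorname{Hom}(A,\Psi I_Z)$ form $\mathcal U^\vee[-1]$.

Let $\zeta$ be the class of the dual of the tautological subbundle on $\mathbb P(\mathcal V)$. In the universal extension (4.3), the first term is twisted by $\zeta$. Therefore
$$\delta=-c_1R\operatorname{Hom}(A,E)=2\zeta+2H.$$
There are three cases.

- If $\mathcal V'$ has rank at least three, then $\delta^2=4$ on a plane in a fibre.
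- If $\mathcal V'$ has rank one, then $n=1$ and $\zeta=H$. So $\delta=4H$ on $\mathbb P(\mathcal V')=S$.
- If $\mathcal V'$ has rank two, then either $n=2$ and $c_1(\mathcal V')=-H$, or $n=1$ and $c_1(\mathcal V')=3H$ by the jet sequence. On the ruled surface over a curve, $\delta^2=4\deg(2H-c_1(\mathcal V'))\ne0$. ∎

**Proposition 4.4.** *For each $i$, there are complete irreducible curves in $D_i^\circ$ that cover a dense subset and on which $N$ has nonzero degree.*

*Proof.* General complete intersection curves in $D_i$, for arbitrary very ample divisors, lie in $D_i^\circ$ by Lemma 4.2. Suppose that $\delta$ has degree zero on all of them. Then $\delta|_{D_i}$ is numerically trivial, by Kleiman's criterion [Kl, Chapter I, §4].

Cut $\Omega'$ by $g-2$ general divisors in a large multiple of $\lambda$. This gives a smooth connected surface $Z\subset\widetilde Y$. On $Z$ the nonzero effective divisors $D_i$ and $D$ satisfy $D_i^2=D_i\cdot D=0$. Also $D^2=0$ by (4.1). By the Hodge index theorem their classes are proportional.

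The map $\widetilde Y\to\overline M$ is quasi-finite. By the Lefschetz theorem for such maps [GM, Part II, §1.2], the restriction
$$H^2(\Omega',\mathbb Q)=H^2(\widetilde Y,\mathbb Q)\to H^2(Z,\mathbb Q)$$
is injective. So $\delta=c[D_i]$ on $\Omega'$ for some $c$, and $\delta^2=c\,\delta\cdot[D_i]$ is numerically trivial. This contradicts Lemma 4.3. ∎

### 4.3. Proof of Theorem 4.1

*Step 1: residues vanish.* Let $\eta$ be any multivalued section of $T^*_{\widetilde Y}(\log D^\circ)$, and suppose that its residue along $D_i^\circ$ is nonzero. The function $\rho$ of Lemma 2.3(1) is a nonzero constant on some curve from Proposition 4.4. Then $N$ has a connection on that curve, so it has degree zero. This is a contradiction.

*Step 2: $b_1(\Omega_t)=0$.* Otherwise Lemma 2.2, with $a=1$, gives a nonzero single-valued logarithmic form on $\widetilde Y$. By Step 1 it is regular. It extends to $\Omega'$, contradicting Theorem 3.1.

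*Step 3: $\kappa$ preserves each $D_i^\circ$.* Cut the closure of $\bigcup_{t\ne0}\Omega_t$ by $g-2$ general divisors in a large multiple of the polarization. We obtain a family of surfaces $Z_t$ whose central fibre $Z_0\subset Y$ is irreducible and nodal. For $t\ne0$, the Lefschetz theorem and Step 2 give $b_1(Z_t)=0$.

The local Milnor fibres of this family are connected, so $H^1(Z_0,\mathbb Q)$ injects into $H^1(Z_t,\mathbb Q)=0$. If $\kappa$ exchanged two components, it would glue two disjoint curves in the connected normalization of $Z_0$. That would give $b_1(Z_0)>0$.

*Step 4: conclusion.* Suppose that every $\Omega_t$, $t\neq 0$, has a nonzero multivalued form. Lemma 2.2 gives a nonzero limit $\eta$, and its residues vanish by Step 1.

If $\eta$ is not regular along $D_i^\circ$, then by Lemma 2.3(2) some $N^{-j}$ has a nonzero algebraic section on $D_i^\circ$. By Step 3 and (4.1), its zero divisor has $\lambda$-degree zero. Since $D_i^\circ\to\overline M$ is quasi-finite, that divisor is empty. So $N^j$ is trivial on $D_i^\circ$, contradicting Proposition 4.4.

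Hence $\eta$ is regular on $\widetilde Y$ and extends to $\Omega'$. This contradicts Theorem 3.1. ∎

## 5. The Hilbert–Chow contraction

In this section we treat divisibility one.

**Theorem 5.1.** *For every $m\ge3$ there is a pair $(X,\lambda)$ of dimension $2m$ and divisibility one such that $\Omega$ has no nonzero multivalued form.*

### 5.1. The limit of the fixed locus

Let $S\to\mathbb P^2$ be a double plane branched along a smooth sextic $C$. Its covering involution acts on $S^{[m]}\to S^{(m)}$. Let $\lambda$ be the class induced by $\mathcal O_{\mathbb P^2}(1)$, and let $\delta$ be the exceptional class.

Choose a disc in $\operatorname{Def}(S^{[m]},\lambda)$ transverse to $\operatorname{Def}(S^{[m]},\delta)$. By [FMOS1, Proposition 2.1, Corollary 2.2 and Example 2.4], the family over this disc contracts to a projective smoothing of $S^{(m)}$ with a fibrewise involution. The other fibres are pairs $(X_t,\lambda_t)$ of square two and divisibility one.

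Consider the stratum of $S^{(m)}$ where exactly two points coincide. The class $\delta$ does not remain of type $(1,1)$ to first order. So the exceptional curves over this stratum have normal bundle $\mathcal O(-1)^2\oplus\mathcal O^{2m-2}$ in the smooth family. The contracted family thus has transverse ordinary threefold double points there. In Lemma 2.4, this means that $\varphi$ is $t^2$ times a unit.

The components of the fixed locus in $S^{(m)}$ are the images of
$$Y_k=(\mathbb P^2)^{(k)}\times C^{(m-2k)}.$$
Let $Y$ be the open subset consisting of the reduced cycles in $Y_0\cup Y_1$ together with
$$D=\{2p+Z:\ p+Z\text{ is a reduced divisor on }C\}.$$
The normalization of $Y$ is $Y_0^\circ\sqcup Y_1^\circ$. Here $Y_0^\circ\subset C^{(m)}$ has complement of codimension two, and $Y_1^\circ$ consists of the pairs $(q,Z)$ with $Z$ reduced and $q\notin Z$.

Near each point of $D$, the family of fixed loci is $xy=t^2$, with further coordinates $(p,Z)$. The component $Y_0$ is $\{y=t=0\}$ and $Y_1$ is $\{x=t=0\}$. We choose the coordinates so that on $Y_0$, in terms of a local coordinate on $C$,
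$$x=u^2,\qquad u=p_1-p_2,\qquad p=(p_1+p_2)/2,\qquad Z=p_3+\dots+p_m,$$
and so that on $Y_1$ the coordinate $Z$ is the second projection.

Suppose that every $\Omega_t$, $t\ne0$, has a nonzero multivalued form. Let $\eta$, $\widetilde\eta$ and $\mathcal E$ be as in §2.2. Multivalued forms on a projective manifold are closed, because their branches are holomorphic forms on a resolved splitting cover. Hence the limit $\eta$ is closed.

Put $\mathcal Q=T^*_{\mathbb P^2}(\log C)$. Symmetric powers of the resolution $0\to\mathcal O(-6)\to\mathcal O(-1)^3\to\mathcal Q\to0$ give a vanishing in the style of Sakai [Sa]:
$$H^0(\mathbb P^2,\operatorname{Sym}^j\mathcal Q\otimes\mathcal O(l))=0\quad\text{for }l<j.\tag{5.1}$$
The form $\eta|_{Y_1^\circ}$ extends across the codimension two locus $q\in Z$. By (5.1), its $\mathcal Q$-component vanishes, so it is pulled back from the second factor.

By the gluing, $\eta$ has zero residue on both sides of $D$, and $\eta|_D$ has no $dp$-component. If $\eta$ vanished on $Y_0^\circ$, it would vanish on $D$ and then on $Y_1^\circ$. So $\eta\ne0$ on $Y_0^\circ$.

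### 5.2. The order along the diagonals

On $Y_0^\circ$ put $r=\langle\eta,u\partial_u\rangle$.

**Lemma 5.2.** *The multivalued function $u^{-1/3}r$ is regular along $u=0$. Its restriction to $u=0$ stays bounded as $p$ tends to a point of the reduced divisor $Z$.*

*Proof.* Locally extend the projection $\mathcal E|_{Y_1^\circ}\to\mathcal Q\simeq\mathcal O^2$ to a map $\mathcal E\to\mathcal O^2$. Let $\theta$ be the image of $\widetilde\eta$. Away from $D$, another extension changes $\theta$ by $O(|t|)$. So
$$c=\min(\operatorname{ord}_{Y_1}\theta,\ 1/3)$$
is well defined. The limits of $t^{-c}\theta$ glue to a multivalued section $\theta_1$ of $\mathcal Q$ on $Y_1^\circ\setminus D$. It is nonzero if $c<1/3$.

On $xy=t^2$, the divisor of $x$ is $2Y_1$. By normality, $x^{-c/2}\theta=y^{c/2}t^{-c}\theta$ is regular near $D$. So $\theta_1$ has a pole of order at most $c/2$ along the sextic. It extends across $q\in Z$ as a multivalued section of $\mathcal Q\otimes\mathcal O(3c)$. Now (5.1) forces $c=1/3$.

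The relative logarithmic field $x\partial_x-y\partial_y$ is tangent to the planes in $Y_1$, and it restricts to $\frac12u\partial_u$ on $Y_0$. So we may take $r/2$ to be the restriction of a component of $\theta$. This proves the first assertion. It also identifies $u^{-1/3}r|_D$ with a component of $2y^{1/6}\theta_1|_D$.

It remains to compare $y$ with a local equation of $C\subset\mathbb P^2$ as $p$ approaches $Z$. The equation $xy=t^2$ defines an algebraic trivialization over $D$ of
$$N_{D/Y_0}\otimes N_{D/Y_1}=K_C^{-2}\otimes\mathcal O_C(6)\simeq\mathcal O_C .$$
We view it as a rational function on $C\times C^{(m-2)}$. Over the reduced divisors $Z$, its divisor is a multiple of the irreducible incidence divisor $\{p\in Z\}$. The multiple is zero, because the divisor has degree zero on $C\times\{Z\}$. So along $D$ the function $y$ differs from a local equation of $C$ by a factor that remains a unit at $p\in Z$. The second assertion follows. ∎

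From now on we pull $\eta$ back to $C^m$. Let $U\subset C^m$ be the open set where at most one group of points coincides, and that group has size at most three. Its complement has codimension at least two.

Blow up the triple diagonals in $U$. Each exceptional divisor $E$ is a $\mathbb P^1$-bundle. A fibre $\ell$ meets the strict transforms of the diagonals in three points.

**Lemma 5.3.** *The form $\eta$ is logarithmic along $E$ with zero residue, and it restricts to zero on the fibres $\ell$.*

*Proof.* Near $p_1=p_2=p_3$ use the coordinates $\rho=p-p_3$ and $\zeta=u/\rho$. Then
$$E=\{\rho=0\},\qquad\zeta\partial_\zeta=u\partial_u,\qquad\rho\partial_\rho=u\partial_u+\rho\partial_p .$$
Let $e=\min(\operatorname{ord}_E\eta,0)$, where the order is taken in the logarithmic cotangent bundle. Consider $\rho^{-e}\eta$ on a fibre $\ell$, where $N_E^{-e}=\mathcal O_\ell(e)$.

Its residue is a multivalued section of $\mathcal O_\ell(e)$, so it vanishes if $e<0$. If $e=0$ the residue is constant. It vanishes at $\zeta=0$, because $r$ and the $dp$-component of $\eta$ vanish on the diagonal. So the residue is zero in both cases.

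The component along $\ell$ is therefore defined. It is the multivalued section $\rho^{-e}r\,d\zeta/\zeta$ of $\mathcal O_\ell(1+e)$. The function
$$\zeta^{-1/3}\rho^{-e}r=\rho^{1/3-e}\,u^{-1/3}r$$
is regular near $\zeta=\rho=0$, since it has nonnegative order along both divisors. By Lemma 5.2, its restriction to $\zeta=0$ tends to zero as $\rho\to0$.

Thus the component along $\ell$ vanishes to order strictly greater than $1/3$ at $\zeta=0$. The same holds at the other two boundary points. Since $1+e\le1$, this component is zero.

What remains is a multivalued section of $\mathcal O_\ell(e)^{m-2}$. If $e<0$ it also vanishes, contradicting the definition of $e$. So $e=0$. ∎

### 5.3. Proof of Theorem 5.1

Let $\pi:W\to U$ be a finite normal cover on which $\eta$ splits into branches $\eta_i$. Let $\widetilde W\to W$ be a resolution that dominates the blow-up of $U$.

The $\eta_i$ are closed logarithmic forms with zero residues, so they are holomorphic on $\widetilde W$. Each fibre of $\widetilde W\to W$ maps to a point or to a curve $\ell$ of the blow-up. By the vanishing of the residues and Lemma 5.3, the $\eta_i$ restrict to zero on these fibres. They therefore have primitives near each fibre. By normality, $\eta_i=dh_i$ locally on $W$, with $h_i$ holomorphic.

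The functions $\pi_*\sum_i|h_i|^2$ are continuous and plurisubharmonic, and they are well defined up to pluriharmonic functions. They are the local potentials of a nonzero closed positive $(1,1)$-current $\Theta$ on $U$. This current extends to $C^m$, since the complement of $U$ has codimension at least two.

For $I\subset\{1,\dots,m\}$, let $\gamma_I\subset C^m$ be a curve on which the coordinates in $I$ are equal and move, while the others are fixed general points.

The curves $\gamma_{ij}$ lie in $U$. The $h_i$ are locally constant over them, because $\eta|_D$ has no $dp$-component. Since the potentials are continuous,
$$[\Theta]\cdot\gamma_{ij}=0.$$
The curves $\gamma_i$ and $\gamma_{ijk}$ meet $U$, so the potentials are not identically $-\infty$ on them. Hence $[\Theta]$ has nonnegative degree on these curves.

The modified diagonal of Gross and Schoen [GS] is homologically trivial, by the Künneth formula. Explicitly,
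$$[\gamma_{ijk}]+[\gamma_i]+[\gamma_j]+[\gamma_k]=[\gamma_{ij}]+[\gamma_{ik}]+[\gamma_{jk}].$$
Since $m\ge3$, it follows that $[\Theta]\cdot\gamma_i=0$ for every $i$. The mass of $\Theta$ for a product Kähler metric is a positive combination of these numbers. So $\Theta=0$, a contradiction. ∎

## 6. Rigidity of the multiples

In this section we deduce the results of the introduction.

*Proof of Theorems 1.3 and 1.2.* For fixed $m$ and divisibility, the moduli space of pairs $(X,\lambda)$ is irreducible; see [FMOS1, §1.2]. For each $a$, consider the locus where $\Omega$ has a nonzero $a$-valued form.

This locus is constructible, by the description in terms of power sums. It is closed by Lemma 2.2, applied to smooth families. It is a proper subset by Theorem 4.1 or Theorem 5.1. This proves Theorem 1.3, and Lemma 2.1 gives Theorem 1.2. ∎

*Proof of Corollary 1.4.* The varieties $\Omega$ in one family are diffeomorphic, so we may take $X$ very general. A holomorphic one-form on a finite étale cover defines a multivalued form on $\Omega$, and is therefore zero.

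For representations we use the standard argument recalled in [HLM]. The eigenvalues of a Higgs field define a multivalued form, so the Hitchin map of $\Omega$ is zero in every rank. By Simpson's properness theorem and the nonabelian Hodge homeomorphism, the character varieties of $\pi_1(\Omega)$ are compact. Being affine, they are finite. ∎

## References

[ACGH] E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, *Geometry of algebraic curves I*, Springer, 1985.

[Ar] A. Aravena, *Fano visitor problem for K3 surfaces*, arXiv:2410.06436.

[Ba] D. Barlet, *Espace analytique réduit des cycles analytiques complexes compacts d'un espace analytique complexe de dimension finie*, Lecture Notes in Math. 482, 1975.

[DW] Y. Deng, B. Wang, *Linear Chern–Hopf–Thurston conjecture*, arXiv:2405.12012.

[Do] S. Donaldson, *Deformations of multivalued harmonic functions*, arXiv:1912.08274.

[FMOS1] L. Flapan, E. Macrì, K. O'Grady, G. Saccà, *The geometry of antisymplectic involutions, I*, Math. Z. 300 (2022); arXiv:2102.02161.

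[FMOS2] L. Flapan, E. Macrì, K. O'Grady, G. Saccà, *The geometry of antisymplectic involutions, II*, arXiv:2309.02238.

[GM] M. Goresky, R. MacPherson, *Stratified Morse theory*, Springer, 1988.

[GS] B. Gross, C. Schoen, *The modified diagonal cycle on the triple product of a pointed curve*, Ann. Inst. Fourier 45 (1995).

[He] S. He, *The branched deformations of the special Lagrangian submanifolds*, arXiv:2202.12282.

[HLM] S. He, J. Liu, N. Mok, *The spectral base and quotients of bounded symmetric domains*, arXiv:2401.15852.

[Hu] D. Huybrechts, *Derived and abelian equivalence of K3 surfaces*, J. Algebraic Geom. 17 (2008).

[Kl] S. Kleiman, *Toward a numerical theory of ampleness*, Ann. of Math. 84 (1966).

[La] R. Lazarsfeld, *Brill–Noether–Petri without degenerations*, J. Differential Geom. 23 (1986).

[Sa] F. Sakai, *Symmetric powers of the cotangent bundle and classification of algebraic varieties*, Lecture Notes in Math. 732, 1979.

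[Z] V. Zuliani, *Hodge numbers of a Fano eightfold of K3 type*, arXiv:2512.14249.
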